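# Counting Inner Products by Super-Resolution, and a Near-Cubic Lower Bound for SYM∘THR Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given two lists of $n$ vectors in $\{0,1\}^d$ with $d=c\log n$, we compute the exact distribution of their inner products deterministically in time $n^{2-\Omega(1/(\sqrt c\,\log^{5/4}c))}d^{O(1)}$. The best previous saving in the exponent was $1/(c\log^2c)$, and it required randomness. The same method shows that $\mathsf E^{\mathsf{NP}}$ requires SYM∘THR circuits with $N^3/\mathrm{polylog}\,N$ gates, where previous gate bounds stopped at $N^{2.5-\varepsilon}$. The main idea is to compute only the low-frequency Fourier coefficients of a histogram, to very high precision, and then recover the whole histogram using integrality.

## 1. Introduction

### Previous results

In #InnerProduct we are given two lists of $n$ vectors in $\{0,1\}^d$, with $d=c\log n$, and a target $t$. We must count the pairs with inner product $t$. For $t=0$ this takes time $n^{2-\Omega(1/\log c)}$ [AWY15, CW16]. General targets have been much harder. The table gives the best bounds known to us. A saving $\sigma$ means time $n^{2-\Omega(\sigma)}$.

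| Task | Algorithm | Saving $\sigma$ | Source |
|---|---|---|---|
| Counting | deterministic | $\sqrt{\log\log n/(c\log^2c\,\log n)}$ | Björklund–Kaski [BK20] |
| Counting | randomized | $1/(c\log^2c)$ | Alman–Williams [AW15], [BK20] |
| Minimum or maximum only | deterministic | $1/(c\log^2c)$ | Alman–Chan–Williams [ACW16] |
| Minimum or maximum only | randomized | $1/(\sqrt c\log^{3/2}c)$ | [ACW16] |
| **Counting, all targets** | **deterministic** | $1/(\sqrt c\log^{5/4}c)$ | **this paper** |

Both earlier counting algorithms stop below dimension $\log^2n$. The deterministic one takes time $n^{2-o(1)}$ even for constant $c$. Björklund and Kaski describe derandomizing the faster one as challenging. They also note that their approach does not turn the algorithms of [ACW16] into counting algorithms.

The recently announced refutations of ETH and of the hyperclique hypothesis are not known to help with this problem; see [ALPPW26, Chu26] for these developments.

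A **SYM∘THR circuit** with $d$ gates computes $f(G_1+\dots+G_d)$. Here $f$ is arbitrary and each $G_i$ is a linear threshold function with arbitrary weights. Repeated gates are counted with multiplicity.

For depth-two circuits on $N$ inputs, Tamaki [Tam16] and [ACW16] gave satisfiability algorithms and $\mathsf E^{\mathsf{NP}}$ lower bounds up to nearly $N^2$ gates. Chen, Tal and Wang [CTW26], whose main target is THR∘THR, raised the gate lower bounds to $N^{2.5-\varepsilon}$. Nag [Nag26] proved near-cubic bounds on the number of *wires*.

### New results

**Theorem 1.** Let $X,Y$ be lists of $n$ vectors in $\{0,1\}^d$, where $d=c\log n$ and $c\ge2$. A deterministic algorithm computes, for every $x\in X$ and every $t$, the number of $y\in Y$ with $\langle x,y\rangle=t$, in total time
$$n^{2-\Omega\left(1/(\sqrt c\,\log^{5/4}c)\right)}\,d^{O(1)}.$$
The same holds for Hamming distance. Within this time one can also find a nearest and a farthest neighbor of every $x$.

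The time is $n^2/(\log n)^{\omega(1)}$ whenever $d=o(\log^3n/(\log\log n)^{9/2})$.

**Theorem 2.** Some language in $\mathsf E^{\mathsf{NP}}$ requires SYM∘THR circuits with more than $N^3/\log^7N$ gates for infinitely many input lengths $N$.

**Theorem 3.** Fix $0<\varepsilon\le1$. Consider circuits $f(G_1+\dots+G_d)$ on $N$ variables with $d\le N^{3-\varepsilon}$. Each $G_i$ is a symmetric function of a set of literals, or a threshold function with $N^{O(1)}$-bit weights. The satisfying assignments of such a circuit can be counted deterministically in time $2^{N-\Omega(N^{\varepsilon/5})}$.

**Theorem 4.** For independent uniformly random vectors, an always-correct algorithm computes the counts of Theorem 1 in expected time $n^{2-\Omega(1/(c^{1/3}\log^{4/3}c))}d^{O(1)}$.

**Limits.** We do not reach the saving $1/\log c$ known for $t=0$. Björklund and Kaski showed that this saving would give a $2^{n-\Omega(n/\log n)}$ algorithm for the permanent. That is no longer evidence against it, since Curticapean [Cur26] has obtained $(2-\varepsilon)^n$. Theorem 2 does not cover a top threshold gate with large weights.

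### The method

Split $Y$ into blocks of size $2^\ell$. As in [AWY15, AW15], rectangular matrix multiplication sums any polynomial of degree $k\approx\log n/\log c$ over every block, for every $x$.

The inner product $m$ ranges over $\{0,\dots,d\}$, so $\exp(2\pi\mathrm i\theta m)$ oscillates too fast for a polynomial of that degree. However, subtracting an *integer* estimate of $\theta m$ does not change the exponential. For $\theta<1/M$, sampling coordinates gives such an estimate with error about $\sqrt{d\ell/M}$. Once $k$ exceeds this error by a constant factor, Taylor's formula gives $k$ bits of the Fourier coefficient at $\theta$ of the block's histogram.

We obtain only the frequencies below $1/M$. But the histogram has integer entries, so $O(M\ell)$ bits of each of these coefficients determine it. Balancing gives $k\approx d^{1/3}\ell^{2/3}$, whereas the probabilistic polynomials of [AW15] have degree $\sqrt{d\ell}$.

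**Credit.** Reconstructing the whole histogram from aggregates is the theme of [BK20]. Sampling coordinates comes from [AW15, ACW16], and polynomials modulo 1 are studied in [BHLR19]. Lemma 6 is a discrete form of an inequality of Borwein and Erdélyi [BE97]. That inequality and the linear-programming decoder are familiar from trace reconstruction [HMPW08, DOS17, NP17]. Section 7 uses Williams's algorithmic method [Wil13], restrictions of threshold gates as in [KW16, CTW26], and an XOR encoding in the style of Andreev's function.

## 2. Conventions and moments

Logarithms are binary, and $\chi(t)=\exp(2\pi\mathrm it)$. The notation $\tilde O$ hides a factor $(d\log n)^{O(1)}$ with an absolute exponent.

Let $X,Y$ be index sets of size $n$, and put $s=2^\ell$. Partition $Y$ into $\lceil n/s\rceil$ blocks of size at most $s$. A **cell** is a set $\{x\}\times B$, where $B$ is a block. The **histogram** of a function on a cell records how often each value occurs there.

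A **factorization of dimension $D$** of $v:X\times Y\to\mathbb Z$ is an explicit representation $v(x,y)=\langle\alpha(x),\beta(y)\rangle$. The vectors lie in $\mathbb Z^D$ and have entries of absolute value $(d\log n)^{O(1)}$. Our integer parameters will always satisfy
$$\ell\ge2,\qquad 2\ell\le k\le\tfrac1{10}\log n,\qquad\binom{D+k}{k}\le n^{1/10}.\tag{1}$$

We use Coppersmith's theorem [Cop82]: a $P\times P^{0.17}$ matrix can be multiplied by a $P^{0.17}\times P$ matrix in $P^2\,\mathrm{polylog}\,P$ operations. See [Wil18] for an implementation over finite fields. By Chinese remaindering, integer entries cost an extra factor polynomial in their bit length.

**Lemma 5.** Assume (1), and let $v$ have a factorization of dimension at most $D$.

(a) Given $\lceil n/s\rceil$ disjoint sets $B\subseteq Y$, all sums $\sum_{y\in B}v(x,y)^h$ with $x\in X$ and $0\le h\le k$ can be computed in time $\tilde O(n^2/s)$.

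(b) The totals $\sum_{x,y}v(x,y)^h$ for $0\le h\le k$ can be computed in time $\tilde O(n^{1.1})$.

*Proof.* The multinomial theorem writes $v(x,y)^h=\langle\alpha_h(x),\beta_h(y)\rangle$ in dimension at most $\binom{D+k}k\le n^{1/10}$. These vectors have $\tilde O(1)$-bit entries and can all be listed in time $\tilde O(n^{1.1})$.

For (b), sum the vectors on each side and take one inner product.

For (a), sum $\beta_h(y)$ over each $B$. Put $P=\lceil n/s\rceil\ge n^{0.9}$. The remaining matrix product splits into at most $s$ products of Coppersmith's shape, and so costs $\tilde O(sP^2)=\tilde O(n^2/s)$. ∎

## 3. Recovering a histogram from low frequencies

Fix an integer $M\ge2$, and set
$$L=M(d+1),\qquad\Theta=\{j/L:0\le j\le d\}\subset[0,1/M).$$
We treat $g\in\{1,2\}$ variables. The case $g=2$ is needed only for Theorem 2. Order $\{0,\dots,d\}^g$ lexicographically, and apply $\chi$ to vectors coordinatewise.

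**Lemma 6.** Let $E(z)=\sum_{t\in\{0,\dots,d\}^g}\eta_tz^t$ have complex coefficients with $\sum_t|\eta_t|\le1$. If $\eta_t=0$ for all $t<t^*$, then
$$\max_{\theta\in\Theta^g}|E(\chi(\theta))|\ge|\eta_{t^*}|^{M^g}.$$

*Proof.* First let $g=1$. Put $E_0(z)=E(z)/z^{t^*}$ and
$$\Phi(z)=\prod_{a=0}^{M-1}E_0(\chi(a/M)z).$$
This polynomial is invariant under $z\mapsto\chi(1/M)z$. Hence $\Phi(z)=\Psi(z^M)$, where $\deg\Psi\le d$ and $\Psi(0)=\eta_{t^*}^M$.

As $\theta$ ranges over $\Theta$, the number $\chi(\theta)^M$ ranges over the $(d+1)$-th roots of unity. The average of $\Psi$ over these roots is $\Psi(0)$. So some $\theta$ has $|\Phi(\chi(\theta))|\ge|\eta_{t^*}|^M$. Every factor of this product has modulus at most 1, and the factor $a=0$ has modulus $|E(\chi(\theta))|$. This proves the case $g=1$.

For $g=2$, write $E=\sum_{t\ge t_1^*}z_1^tE_t(z_2)$. The first case gives $\theta_2$ with $|E_{t_1^*}(\chi(\theta_2))|\ge|\eta_{t^*}|^M$. Now apply the first case to $z_1\mapsto E(z_1,\chi(\theta_2))$. ∎

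**Lemma 7.** Let $H:\{0,\dots,d\}^g\to\mathbb Z_{\ge0}$ have sum at most $s$, and put $\delta=\frac15(4s)^{-M^g}$. Suppose that for each $\theta\in\Theta^g$ we are given a complex rational $F_\theta$ within $\delta$ of
$$\widehat H(\theta)=\sum_tH(t)\chi(\theta\cdot t).$$
Then $H$ can be computed deterministically in time polynomial in $d$, $M$, $\ell$ and the input length.

*Proof.* Compute complex rationals $\omega_{\theta,t}$ within $\delta/s$ of $\chi(\theta\cdot t)$. We recover the entries of $H$ in order.

Suppose $H(t)$ is known for $t<t^*$. By linear programming, find a real vector $H'\ge0$ such that:

- $\sum_tH'(t)\le s$;
- $H'(t)=H(t)$ for $t<t^*$;
- for each $\theta$, the real and imaginary parts of $\sum_tH'(t)\omega_{\theta,t}-F_\theta$ have absolute value at most $2\delta$.

The program is feasible, because $H$ is a solution. Every solution satisfies
$$|\widehat{H'}(\theta)-\widehat H(\theta)|\le\delta+2\sqrt2\,\delta+\delta<5\delta\quad\text{for all }\theta.$$

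Suppose $|H'(t^*)-H(t^*)|\ge1/2$. Lemma 6, applied to the coefficients $(H'-H)/(2s)$, then gives a frequency where this difference is at least $2s(4s)^{-M^g}\ge5\delta$. That is a contradiction. So rounding $H'(t^*)$ gives $H(t^*)$. ∎

## 4. The core procedure

Let $m:X\times Y\to\{0,\dots,d\}^g$ and $\theta\in\Theta^g$. A **lift of dimension $D$** for $\theta$ is a function $u_\theta$ with
$$u_\theta(x,y)\equiv\theta\cdot m(x,y)\pmod1\quad\text{for all }x,y,$$
together with a factorization of $Lu_\theta$ of dimension at most $D$.

**Proposition 8.** Assume (1) and $k\ge4M^g\ell$. Suppose we are given a lift of dimension $D$ for every $\theta\in\Theta^g$. In time $\tilde O(n^2/s)$, a deterministic procedure returns for each cell either the exact histogram of $m$ or the symbol "?". It returns the histogram whenever $\max u_\theta-\min u_\theta\le k/70$ on the cell for every $\theta$.

*Proof.* Choose a point $y_B$ in each block $B$. Apply Lemma 5(a) to $Lu_\theta$, once with the blocks and once with the singletons $\{y_B\}$. By the binomial theorem we obtain, for every cell and every $\theta$, the exact rationals
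$$u^0=u_\theta(x,y_B),\qquad\mu_h=\sum_{y\in B}(u_\theta(x,y)-u^0)^h\quad(0\le h\le k).$$

Return "?" if $\mu_{2\ell}>(k/35)^{2\ell}$ for some $\theta$. This does not happen under the stated condition, since then $\mu_{2\ell}\le2^\ell(k/70)^{2\ell}$.

If the cell passes the test, then $|u_\theta-u^0|\le k/35$ throughout the cell. For real $|v|\le k/35$, Taylor's theorem gives
$$\left|\chi(v)-\sum_{h=0}^k\frac{(2\pi\mathrm iv)^h}{h!}\right|\le\frac{(2\pi|v|)^{k+1}}{(k+1)!}\le\left(\frac{2\pi e}{35}\right)^{k+1}\le2^{-k}.$$
Let $H$ be the histogram of the cell. Since $\chi(u_\theta)=\chi(\theta\cdot m)$,
$$\left|\widehat H(\theta)-\chi(u^0)\sum_{h=0}^k\frac{(2\pi\mathrm i)^h}{h!}\mu_h\right|\le s2^{-k}\le\frac\delta2.$$
The last step holds because
$$\log\bigl(10s(4s)^{M^g}\bigr)\le4+\ell+M^g(\ell+2)\le4M^g\ell\le k.$$

Evaluate the approximation numerically to within $\delta/2$ and apply Lemma 7. This takes time $\tilde O(1)$ per cell. ∎

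## 5. Deterministic lifts, and proofs of Theorems 1 and 4

An **$r$-label gate** is a function $G:X\times Y\to\{0,1\}$ specified as follows. Each $x$ and each $y$ has a label in $\{1,\dots,r\}$, and an $r\times r$ table gives the value of $G$ from the two labels. Different gates may use different labels. Inner product and Hamming distance are sums of $d$ two-label gates.

Any function of $b$ such gates with small integer values has a factorization of dimension $r^b$. Take $\alpha(x)$ to be the indicator vector of the tuple of labels of $x$. Let $\beta(y)$ list the value of the function for each possible tuple.

**Lemma 9.** Let $\xi$ be a mean-zero random variable with $\mathbb Ee^{\lambda\xi}\le e^{\lambda^2/4}$ for all real $\lambda$. Then for every real $a$,
$$\mathbb E(a+\xi)^{2\ell}\le(a^2+6\ell)^\ell.$$

*Proof.* Let $\zeta=\xi-\xi'$, where $\xi'$ is an independent copy of $\xi$. By Jensen's inequality it suffices to bound $\mathbb E(a+\zeta)^{2\ell}$.

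The odd moments of $\zeta$ vanish. For $h\ge1$,
$$\frac{\lambda^{2h}\,\mathbb E\zeta^{2h}}{(2h)!}\le\mathbb E\cosh(\lambda\zeta)\le e^{\lambda^2/2}.$$
Taking $\lambda^2=2h$ gives
$$\binom{2\ell}{2h}\mathbb E\zeta^{2h}\le(2\ell)^{2h}\left(\frac e{2h}\right)^h=(2e\ell)^h\left(\frac\ell h\right)^h\le\binom\ell h(6\ell)^h.$$
Multiply by $a^{2\ell-2h}$, sum over $h\ge1$, and add $a^{2\ell}$. ∎

**Proposition 10.** Let $m=G_1+\dots+G_d$ be a sum of $r$-label gates, and let $w\ge1$ be an integer. Assume (1) with $D=2dr^{w^2}$, and
$$k\ge8\ell,\qquad k\ge560w,\qquad k^3w\ge2^{24}d\ell^2,\qquad d^{w^2}\le n^{1/10}.\tag{2}$$
Then the histograms of $m$ on all cells can be computed deterministically in time $\tilde O(n^2/s)$.

The parameter $w$ only saves a logarithmic factor. The case $w=1$ already contains the main argument.

*Proof.* Take $g=1$ and $M=\lfloor k/(4\ell)\rfloor$. Then $M\ge2$ and $M\ge k/(8\ell)$.

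**Integer estimators.** Put $b=w^2$. A *probe* $\sigma$ consists of indices $i_1,\dots,i_b\in\{1,\dots,d\}$ and a shift $\rho\in\{0,\dots,w-1\}$. Define
$$Z_\sigma=\left\lfloor\frac{G_{i_1}+\dots+G_{i_b}+\rho}{w}\right\rfloor,\qquad\xi_\sigma=\frac{wm}d-Z_\sigma.$$

Fix $(x,y)$ and choose $\sigma$ uniformly at random. Given the indices, $Z_\sigma$ lies in an interval of length 1 and has mean $(G_{i_1}+\dots+G_{i_b})/w$. This conditional mean is a sum of $w^2$ independent variables in $[0,1/w]$, and its expectation is $wm/d$.

So $\xi_\sigma$ has mean zero. Hoeffding's lemma, applied to each of the two stages, gives $\mathbb Ee^{\lambda\xi_\sigma}\le e^{\lambda^2/8}e^{\lambda^2/8}$. Thus Lemma 9 applies.

**Choosing probes greedily.** Let $\|\cdot\|_q$ be the $L_q$ norm for the uniform distribution on $X\times Y$. For any real function $\Xi$, Lemma 9 and the triangle inequality in $L_\ell$ give
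$$\mathbb E_\sigma\|\Xi+\xi_\sigma\|_{2\ell}^{2\ell}\le\|\Xi^2+6\ell\|_\ell^\ell\le\bigl(\|\Xi\|_{2\ell}^2+6\ell\bigr)^\ell.$$
Start with $\Xi_0=0$. For $j=1,\dots,d$, choose $\sigma_j$ to minimize the $L_{2\ell}$ norm of $\Xi_j=\Xi_{j-1}+\xi_{\sigma_j}$. By induction,
$$\|\Xi_j\|_{2\ell}^2\le6\ell j.$$

For each candidate $\sigma$, the function $d(\Xi_{j-1}+\xi_\sigma)$ has a factorization of dimension at most $dr+dr^b\le D$. So Lemma 5(b) evaluates its $2\ell$-th moment exactly. There are $wd^b$ candidates per step, and the whole search takes time $\tilde O(n^{1.2})$.

**The lifts.** For $\theta\in\Theta$, let $j=\lfloor\theta d/w\rfloor\le d/(Mw)$, and put
$$u_\theta=\theta m-\sum_{i=1}^jZ_{\sigma_i}=\Xi_j+\left(\theta-\frac{jw}d\right)m.$$
This is a lift of dimension $D$, because each $Z_\sigma$ is integer-valued. The last term lies in $[0,w]$. By (2),
$$\|u_\theta\|_{2\ell}\le\sqrt{\frac{48d\ell^2}{kw}}+w\le\frac k{560}+\frac k{560}=\frac k{280}.$$

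By Markov's inequality, at most $n^2/s^2$ pairs have $|u_\theta|>k/140$. Hence Proposition 8 returns "?" on at most $(d+1)n^2/s^2$ cells. Enumerating the pairs in those cells costs $\tilde O(n^2/s)$. ∎

### Proof of Theorem 1

Write $\lambda=\log n$, and take
$$r=2,\qquad w=\lfloor\sqrt{\log c}\rfloor,\qquad k=\left\lfloor\frac{\lambda}{200\log c}\right\rfloor,\qquad\ell=\left\lfloor2^{-12}\sqrt{k^3w/d}\right\rfloor.$$
Then $\ell+1=\Omega(\lambda/(\sqrt c\log^{5/4}c))$. If $\ell<2$, exhaustive search meets the claimed bound. So assume $\ell\ge2$.

We check (2). The third condition holds by the choice of $\ell$. Since $kw\le\lambda$, we have
$$2\le\ell\le2^{-12}k/\sqrt c.$$
This gives $k\ge8\ell$ and $k\ge2^{13}\sqrt c\ge560w$. It also gives $c\le\lambda^2$ and $\lambda\ge200\cdot2^{13}$. Therefore $w^2\log d\le6\log^2\lambda\le\lambda/10$.

For (1), note that $D\le2c^2\lambda$ and $k\ge\lambda/(400\log c)$. Hence
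$$\log\binom{D+k}k\le k\log\frac{e(D+k)}k\le k\log(801ec^3)\le15k\log c\le\frac\lambda{10}.$$

Proposition 10 now gives all cell histograms within the claimed time. Summing over blocks gives the counts for each $x$. To find a nearest or farthest neighbor of $x$, scan one cell whose histogram contains the extreme value. ∎

### Proof of Theorem 4

Keep the same $k$, and set $\ell=\lfloor2^{-7}(k^4/d)^{1/3}\rfloor$. Then $\ell+1=\Omega(\lambda/(c^{1/3}\log^{4/3}c))$, and again we may assume $\ell\ge2$. Since $k\le d$, we have $\ell\le k/128$.

Use $M=\lfloor k/(4\ell)\rfloor$ and the trivial lifts $u_\theta=\theta m$. Condition (1) holds as above. Put $\Delta=kM/140$, so that
$$\Delta^2\ge\frac{k^4}{(1120\ell)^2}\ge d\ell.$$

Proposition 8 succeeds on every cell where $|m-d/4|\le\Delta$ throughout. By Hoeffding's inequality, a given pair violates this with probability at most $2e^{-2\ell}\le2/s^2$. Enumerating the remaining cells takes expected time $\tilde O(n^2/s)$. ∎

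## 6. Threshold gates, and proof of Theorem 3

Assume $N$ is even, adding an unused variable if necessary. Split the variables into two halves, with assignment sets $X$ and $Y$. Thus $n=2^{N/2}$. We use the standard device of sorting partial sums into buckets.

**Lemma 11.** Let $s^2\le n$. Given $d$ threshold gates with $N^{O(1)}$-bit weights, one can construct $s^2$-label gates that agree with them outside $O(dn^2/s^2)$ *exceptional* cells. Assigning the labels and evaluating the original gates on all exceptional cells takes time $(n^2/s)(dN)^{O(1)}$.

*Proof.* A threshold gate has the form $[\phi(x)\ge\psi(y)]$. Sort the $2n$ values $\phi(x)$ and $\psi(y)$, placing elements of $Y$ first in case of ties. Cut the list into at most $s^2$ intervals of length at most $\lceil2n/s^2\rceil$. Label each element by the index of its interval.

The new gate outputs 1 when the label of $x$ exceeds the label of $y$. It agrees with the original gate unless the two labels are equal. There are $O(n^2/s^2)$ pairs with equal labels, and they are easily listed. Declare their cells exceptional. Each cell has at most $s$ points. ∎

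*Proof of Theorem 3.* Let $\gamma>0$ be a small constant, and take
$$w=1,\qquad\ell=\lfloor\gamma N^{\varepsilon/5}\rfloor,\qquad r=4^\ell,\qquad k=\lceil256N^{1-\varepsilon/3}\ell^{2/3}\rceil.$$
For large $N$, each symmetric bottom gate is an $r$-label gate: the label is the number of true literals in that half. Replace the threshold gates using Lemma 11.

Condition (2) holds for large $N$. So does (1), because for small $\gamma$
$$\log\binom{D+k}k\le k\log(D+1)\le3k\ell=O(\gamma^{5/3}N)\le N/20.$$

Apply Proposition 10, and recompute the exceptional cells directly. This gives the distribution of $G_1+\dots+G_d$, and hence the answer, in time $2^{N-\ell}N^{O(1)}$. ∎

## 7. Proof of Theorem 2

Throughout this section $N$ is large and even, $K\ge3$ is a constant chosen at the end, and
$$\ell=\lceil K\log N\rceil,\qquad T=N^{5/2}/\log^{9/2}N.$$
Exponents written $O(1)$ do not depend on $K$. Other implied constants may.

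For a set $I$ of $\ell$ variables, an **$I$-subcube** is obtained by fixing all variables outside $I$. A gate is **live** on a subcube if it is not constant there.

### 7.1 Evaluating two circuits

**Lemma 12.** Let $C_1,C_2$ be SYM∘THR circuits on $N$ variables, with $d\le N^3$ gates in total and $N^{O(1)}$-bit weights. Let $|I|=\ell$. There is a procedure that takes an auxiliary string of $N^{O(1)}$ bits, runs in time $2^{N-\ell}N^{O(1)}$, and has the following properties.

(a) For every auxiliary string and every $I$-subcube, it returns either "?" or the exact histogram of $(C_1,C_2)$ on that subcube.

(b) Under a suitable distribution on auxiliary strings, each subcube with at most $T$ live gates receives "?" with probability at most $0.01$.

*Proof.* Put $I$ in the second half of the variables, and choose the blocks so that the cells are the $I$-subcubes. Apply Lemma 11 and handle the exceptional cells directly. Let $G_i$ be the resulting label gates. Let $m=(m_1,m_2)$ consist of their sums in the two circuits.

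We use Proposition 8 with
$$g=2,\qquad D=d4^\ell,\qquad k=\left\lfloor\frac N{80\ell}\right\rfloor,\qquad M=\left\lfloor\sqrt{\frac k{4\ell}}\right\rfloor.$$
Since $D\le2^{3\ell}$, we have $\binom{D+k}k\le2^{4\ell k}\le n^{1/10}$. The other numerical hypotheses are immediate.

For $\theta\in\Theta^2$, let $\vartheta_i$ be $\theta_1$ or $\theta_2$, according to the circuit containing gate $i$. The auxiliary string consists of bits $R_{\theta,i}$. For any choice of these bits,
$$u_\theta=\sum_i(\vartheta_i-R_{\theta,i})G_i$$
is a lift of dimension $D$. The histogram of $m$ determines that of $(C_1,C_2)$ on nonexceptional cells. This proves (a).

For (b), choose the bits independently with $\Pr[R_{\theta,i}=1]=\vartheta_i$. Let $z,z'$ lie in a nonexceptional cell with at most $T$ live gates. Then $u_\theta(z)-u_\theta(z')$ is a sum of at most $T$ independent mean-zero terms. Each term has absolute value at most 1 and variance at most $1/M$.

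We have $k=\Theta(N/\log N)$ and $T/M=\Theta(N^2/\log^{7/2}N)$. By Bernstein's inequality,
$$\Pr\bigl[|u_\theta(z)-u_\theta(z')|>k/70\bigr]\le2\exp\left(-\frac{(k/70)^2}{2T/M+k}\right)=\exp\bigl(-\Omega(\log^{3/2}N)\bigr).$$
Take a union bound over the $(d+1)^2s^2=N^{O(K)}$ choices of $\theta,z,z'$. ∎

### 7.2 Masking leaves few live gates

A **projection** is a map $q:\{0,1\}^N\to\{0,1\}^N$ in which each output bit is a literal or a constant.

Let $C(v_1,v_2,v_3)$ be a SYM∘THR circuit on $3N$ inputs. For a **mask** $\sigma=(\sigma_2,\sigma_3)\in\{0,1\}^{2N}$, define
$$C^\sigma(p)=C(p\oplus\sigma_2\oplus\sigma_3,\ \sigma_2,\ \sigma_3).$$
Then $C^\sigma\circ q$ is a SYM∘THR circuit with the same number of gates.

**Lemma 13.** Let $C,C'$ be such circuits with at most $d$ gates each, and let $q,q'$ be projections. There is a set $I$ of $\ell$ variables with the following property. On **every** $I$-subcube, for a uniformly random mask $\sigma$, each of $C^\sigma\circ q$ and $C'^\sigma\circ q'$ has $O(d\ell^2/\sqrt N)$ live gates in expectation.

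*Proof.* Fix $I$, and let $J$ be the set of output positions of $q$ that depend on a variable in $I$. Fix a point $z_0$ of an $I$-subcube, and put $p=q(z_0)$.

Write bits as signs, and consider a gate of $C$ with linear form
$$\Lambda=\sum_i(\alpha_iv_{1i}+\beta_iv_{2i}+\gamma_iv_{3i}).$$
At $z_0$, the vectors $v_1$ and $v_3$ are independent and uniform, and $v_{2i}=p_iv_{1i}v_{3i}$. Thus
$$\Lambda=\sum_i(\alpha_i+\beta_ip_iv_{3i})v_{1i}+\sum_i\gamma_iv_{3i}.$$

Order the positions by decreasing $|\alpha_i|$, and let $\rho(i)\in\{1,\dots,N\}$ be the rank of $i$. Let $i^*$ have the smallest rank in $J$, and put $A=|\alpha_{i^*}|$. If $J$ is empty or $A=0$, the gate is not live. Otherwise, moving within the subcube changes $\Lambda$ by at most $2|J|A$. So the gate can be live only if $\Lambda$ at $z_0$ is within $2|J|A$ of its threshold.

Given $v_3$, let $t$ be the number of positions with $|\alpha_i+\beta_ip_iv_{3i}|\ge A$. Each of the first $\rho(i^*)$ positions qualifies with probability at least $1/2$, independently of the others. So $t$ dominates a $\mathrm{Bin}(\rho(i^*),1/2)$ variable, and $\mathbb E[1/(t+1)]\le2/\rho(i^*)$.

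By the Erdős–Littlewood–Offord inequality [Erd45], given $v_3$, the probability that $\Lambda$ lies in a fixed half-open interval of length $2A$ is at most
$$\binom t{\lfloor t/2\rfloor}2^{-t}\le(t+1)^{-1/2}.$$
Cover the relevant range by $2|J|+1$ such intervals and apply Jensen's inequality:
$$\Pr[\text{the gate is live}]\le(2|J|+1)\sqrt{2/\rho(i^*)}\le5|J|\sum_{i\in J}\rho(i)^{-1/2}.$$

Let $W$ be the sum of $\sum_{i\in J}\rho(i)^{-1/2}$ over all gates of $C$, each with its own ranking. The expected number of live gates is at most $5|J|W$. This bound does not depend on the subcube.

Now take $\lfloor N/\ell\rfloor$ disjoint candidates for $I$. Their sets $J$ are disjoint. So the sizes $|J|$ sum to at most $N$, and the values $W$ sum to at most $2d\sqrt N$. The same holds for $C'$ and $q'$. By Markov's inequality, some candidate has all four quantities at most five times their averages. For this candidate, $|J|=O(\ell)$ and $W=O(d\ell/\sqrt N)$ for both circuits. ∎

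### 7.3 The hard language

We use three standard results.

- **Hierarchy** [Žák83]. There is a unary language $\mathcal L\in\mathsf{NTIME}(2^\nu)\setminus\mathsf{NTIME}(2^\nu/\nu)$. Passing between nondeterministic RAMs and Turing machines costs a factor polylogarithmic in the running time [GS89].
- **Projection verifiers** [BV14, Theorem 1.1]. Let $\mathcal L\in\mathsf{NTIME}(2^\nu)$. From $1^\nu$ one can compute in polynomial time a number $N\le\nu+O(\log\nu)$, projections $q_1,\dots,q_t$ on $\{0,1\}^N$, and a 3-CNF $\varphi$, with the following property. We have $1^\nu\in\mathcal L$ if and only if some $\Pi_0:\{0,1\}^N\to\{0,1\}$ satisfies $\varphi(\Pi_0(q_1(z)),\dots,\Pi_0(q_t(z)))=1$ for all $z$. By padding, we take $N\ge\nu$ and $N$ even.
- **Weights** [MTT61]. Every threshold function on $O(N)$ Boolean inputs has integer weights with $O(N\log N)$ bits.

Lemma 12 handles only two circuits at a time, so we first eliminate the ternary clauses. For each clause of $\varphi$, introduce three *selector* functions $\{0,1\}^N\to\{0,1\}$, one for each literal. Require that:

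1. at every $z$, a selector equal to 1 implies that its literal is true;
2. at every $z$, no two of the three selectors are both 1;
3. the three selectors together take the value 1 exactly $2^N$ times.

Such selectors exist exactly when the clause holds at every $z$.

Thus $1^\nu\in\mathcal L$ if and only if a system in $N^{O(1)}$ unknown functions $\Pi_a$ is solvable. The system consists of the counting equations in item 3 and $N^{O(1)}$ **pair constraints**
$$\forall z:\quad\bigl(\Pi_a(q(z)),\ \Pi_{a'}(q'(z))\bigr)\in\mathcal R,$$
where $q,q'$ are projections and $\mathcal R\subseteq\{0,1\}^2$. For every $a$ we also include the trivial pair constraint $\Pi_a(z)=\Pi_a(z)$.

Let $(\Pi_a)$ be the lexicographically first solution, or all zeros if there is none. Define
$$F(1^\nu,a,v_1,v_2,v_3)=\Pi_a(v_1\oplus v_2\oplus v_3).$$
The input length is $\Theta(N)$. The solution can be found bit by bit with an NP oracle in time $2^{O(N)}$. So $F\in\mathsf E^{\mathsf{NP}}$.

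Suppose that $F$ has circuits within the bound of Theorem 2 at all large lengths. Fixing $\nu$ and $a$ gives circuits $C_a$ with $O(N^3/\log^7N)$ gates such that $C_a^\sigma=\Pi_a$ for every mask $\sigma$. We derive a contradiction by deciding $\mathcal L$ too quickly.

### 7.4 The verifier

Put $Q=1000N+1$. On input $1^\nu$, guess circuits $C_a$ with at most $N^3/2$ gates each and $O(N\log N)$-bit weights. Also guess masks $\sigma_1,\dots,\sigma_Q$. Whatever the guesses are, they define functions
$$\widetilde\Pi_a(p)=\operatorname{majority}_{1\le h\le Q}\,C_a^{\sigma_h}(p).$$

**Pair constraints.** For each pair constraint, guess a set $I$ of $\ell$ variables. For each of the $Q^2$ pairs $(h,h')$, guess an auxiliary string and run Lemma 12 on
$$C_a^{\sigma_h}\circ q\qquad\text{and}\qquad C_{a'}^{\sigma_{h'}}\circ q'.$$
Say that $(h,h')$ *certifies* a subcube if the run returns a histogram supported on $\mathcal R$. Reject unless every subcube is certified by at least $4/5$ of the pairs.

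**Counting equations.** Consider the trivial constraint for $a$ and one of its subcubes. By averaging, some $h$ certifies this subcube together with at least $4/5$ of the indices $h'$. For those $h'$, the circuits $C_a^{\sigma_h}$ and $C_a^{\sigma_{h'}}$ agree throughout the subcube. Hence $C_a^{\sigma_h}=\widetilde\Pi_a$ there, and the returned histogram gives the number of ones of $\widetilde\Pi_a$ on the subcube.

Sum these numbers over the subcubes. Accept if all counting equations hold.

**Soundness.** Suppose the verifier accepts. Fix a pair constraint and a point $z$. For more than $1/4$ of the pairs $(h,h')$, both circuits take their majority values at $z$. Since $1/4+4/5>1$, one of these pairs certifies the subcube containing $z$. So $(\widetilde\Pi_a)$ satisfies the constraint at $z$. It also satisfies the counting equations. Hence $1^\nu\in\mathcal L$.

**Completeness.** Suppose $1^\nu\in\mathcal L$. Guess the correct circuits, and choose each $I$ by Lemma 13. The expected number of live gates of either circuit on any subcube is
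$$O(N^{5/2}/\log^5N)=o(T).$$
So a random mask leaves more than $T/2$ gates live with probability at most $0.01$.

Choose the $Q$ masks independently. Fix a constraint, one of its two circuits, and a subcube. By Hoeffding's inequality, the probability that more than $0.05Q$ masks leave over $T/2$ gates live is at most $e^{-2(0.04)^2Q}\le e^{-3N}$. There are only $2^NN^{O(1)}$ such cases, so some choice of masks is good in all of them.

With these masks, on every subcube at least $0.9Q^2$ pairs $(h,h')$ have at most $T$ live gates in total. Choose the auxiliary strings independently as in Lemma 12(b). For a fixed subcube, more than $0.1Q^2$ of these pairs return "?" with probability $e^{-\Omega(Q^2)}$. By another union bound, some choice of strings gives at least $0.8Q^2$ histograms on every subcube.

All returned histograms are supported on $\mathcal R$, because every $C_a^{\sigma_h}$ equals $\Pi_a$. The counting equations hold for the same reason. So the verifier accepts.

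**Running time.** The verifier makes $N^{O(1)}$ calls to Lemma 12. Including the change of machine model, its time is
$$2^{N-\ell}N^{O(1)}\le2^\nu\nu^{O(1)-K}.$$
The exponent $O(1)$ does not depend on $K$. For large $K$ this puts $\mathcal L$ in $\mathsf{NTIME}(2^\nu/\nu)$, a contradiction. Theorem 2 follows. ∎

## References

- **[ACW16]** J. Alman, T. M. Chan, R. Williams. Polynomial representations of threshold functions and algorithmic applications. FOCS 2016.
- **[ALPPW26]** J. Alman, B. Li, N. Pant, K. Pratt, R. Williams. Finding hypercliques faster than brute force. arXiv:2611.05082.
- **[AW15]** J. Alman, R. Williams. Probabilistic polynomials and Hamming nearest neighbors. FOCS 2015.
- **[AWY15]** A. Abboud, R. Williams, H. Yu. More applications of the polynomial method to algorithm design. SODA 2015.
- **[BE97]** P. Borwein, T. Erdélyi. Littlewood-type problems on subarcs of the unit circle. Indiana Univ. Math. J. 46, 1997.
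- **[BHLR19]** A. Bhrushundi, K. Hosseini, S. Lovett, S. Rao. Torus polynomials: an algebraic approach to ACC lower bounds. ITCS 2019.
- **[BK20]** A. Björklund, P. Kaski. Counting short vector pairs by inner product and relations to the permanent. arXiv:2007.14092.
- **[BV14]** E. Ben-Sasson, E. Viola. Short PCPs with projection queries. ICALP 2014.
- **[Chu26]** N. Chukhin. Exhaustive search is hard to beat in constant depth for hyperclique and orthogonal vectors. arXiv:2611.06231.
- **[Cop82]** D. Coppersmith. Rapid multiplication of rectangular matrices. SIAM J. Comput. 11, 1982.
- **[CTW26]** L. Chen, A. Tal, Y. Wang. Super-quadratic lower bounds for depth-2 linear threshold circuits. ECCC TR26-039.
- **[Cur26]** R. Curticapean. Get permanent results faster by counting stars. arXiv:2611.03636.
- **[CW16]** T. M. Chan, R. Williams. Deterministic APSP, orthogonal vectors, and more. SODA 2016.
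- **[DOS17]** A. De, R. O'Donnell, R. Servedio. Optimal mean-based algorithms for trace reconstruction. STOC 2017.
- **[Erd45]** P. Erdős. On a lemma of Littlewood and Offord. Bull. Amer. Math. Soc. 51, 1945.
- **[GS89]** Y. Gurevich, S. Shelah. Nearly linear time. Logic at Botik, 1989.
- **[HMPW08]** T. Holenstein, M. Mitzenmacher, R. Panigrahy, U. Wieder. Trace reconstruction with constant deletion probability and related results. SODA 2008.
- **[KW16]** D. Kane, R. Williams. Super-linear gate and super-quadratic wire lower bounds for depth-two and depth-three threshold circuits. STOC 2016.
- **[MTT61]** S. Muroga, I. Toda, S. Takasu. Theory of majority decision elements. J. Franklin Inst. 271, 1961.
- **[Nag26]** D. Nag. Almost-everywhere near-cubic wire lower bounds for SYM∘THR and THR∘THR. ECCC TR26-167.
- **[NP17]** F. Nazarov, Y. Peres. Trace reconstruction with $\exp(O(n^{1/3}))$ samples. STOC 2017.
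- **[Tam16]** S. Tamaki. A satisfiability algorithm for depth two circuits with a sub-quadratic number of symmetric and threshold gates. ECCC TR16-100.
- **[Wil13]** R. Williams. Improving exhaustive search implies superpolynomial lower bounds. SIAM J. Comput. 42, 2013.
- **[Wil18]** R. Williams. New algorithms and lower bounds for circuits with linear threshold gates. Theory of Computing 14(17), 2018.
- **[Žák83]** S. Žák. A Turing machine time hierarchy. Theoret. Comput. Sci. 26, 1983.
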